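\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\Prf}{\noindent\textbf{Proof.\ }}
\newcommand{\bx}{\hfill$\blacksquare$\medbreak}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wot}{\textsc{wot}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tr}{\operatorname{tr}}
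\newcommand{\vtens}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{Self-adjoint free semigroup algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which von Neumann algebras can be generated, without taking adjoints, by isometries with orthogonal ranges.

We prove that a von Neumann algebra on a separable Hilbert space is a free semigroup algebra if and only if it is injective and properly infinite. Thus the hyperfinite II$_\infty$ factor and every injective factor of type III occur. Moreover a generic Cuntz family in such an algebra generates it.

We also show that the von Neumann algebras appearing in the structure theorem for free semigroup algebras are exactly the injective ones. Finally, we list the self-adjoint free semigroupoid algebras of every countable directed graph.
\end{abstract}

\maketitle

\section{Introduction}

A free semigroup algebra is the unital \wot-closed algebra generated by $n\ge2$ isometries with pairwise orthogonal ranges. These algebras were introduced by Davidson and Pitts \cite{DP}, and they carry spatial information about representations of the Cuntz algebra. The structure theorem of Davidson, Katsoulis and Pitts \cite{DKP} splits each of them into an analytic part and a slice of a von Neumann algebra. The analytic part, when present, is always the same algebra $\fL_n$. The theorem does not say which von Neumann algebras appear in the other part.

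It was asked in \cite{DKP} whether the analytic part can be absent, so that the whole algebra is self-adjoint. Read \cite{Read} showed that it can: $\B(\cH)$ is a free semigroup algebra. Davidson \cite{Dav} simplified the construction. Davidson, Dor-On and Li \cite{DDL}, and then Dor-On and Linden \cite{DL}, carried it over to finite directed graphs by means of road colourings. This leaves the problem of deciding \emph{which} von Neumann algebras are free semigroup algebras. As far as we know, all previous examples are of type I, and it was open whether a factor of type II or III can occur.

In this paper we solve that problem. There are two evident obstructions. The algebra must be properly infinite, and it must be injective because the Cuntz algebras are nuclear. Theorem~\ref{main} shows that there are no others, and that the generators may be chosen generically. Theorem~\ref{part} shows that every injective von Neumann algebra, finite or not, is the von Neumann part of a free semigroup algebra. Theorem~\ref{graph} and Proposition~\ref{rest} give the corresponding classification for all countable graphs.

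One of our lemmas uses an idea of Davidson and Katsoulis \cite{DK}. They attach a finite dimensional representation to a primitive cycle and a phase. This representation maps onto a full matrix algebra, and averaging over the phase isolates a single Fourier coefficient. They use it to study nest representations, and their faithful irreducible representations are not $*$-extendible. We use the same cycles, scaled to be coisometric, to show that almost every row coisometry in a finite dimensional C*-algebra generates it (Lemma~\ref{cycles}). An ergodic average over words then isolates one finite dimensional representation inside any other representation. This gives interpolation by polynomials with no loss of norm (Proposition~\ref{interp}). Because the bound does not depend on the dimension, a category argument passes to the limit.

\begin{rem}
Read's theorem is not used, so we obtain a new proof of it. Throughout the paper, von Neumann algebras are non-zero and act on separable Hilbert spaces.
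\end{rem}

\section{Notation and Background}

We write $xy^*$ for the operator $z\mapsto\ip{z,y}x$. Let $n$ be a positive integer. An $n$-tuple $A=(A_1,\dots,A_n)$ of operators is a \emph{row coisometry} if $\sum_i A_iA_i^*=I$. It is a \emph{Cuntz family} if in addition $A_i^*A_j=\delta_{ij}I$. The universal C*-algebra of a Cuntz family is $\cO_n$. We allow $n=1$, where $\cO_1=\mathrm{C}(\bT)$, only because it is needed for cycle graphs.

For a word $w=i_1\cdots i_k$ in the letters $1,\dots,n$, put $|w|=k$ and $A_w=A_{i_1}\cdots A_{i_k}$. A \emph{polynomial} $p$ is a finite linear combination of words. We write $p(A)$ for its value at $A$, and $\|p\|$ for its norm in $\cO_n$. Let $\cP_m$ be the span of the words of length at least $m$.

The left creation operators $L_1,\dots,L_n$ on the Fock space generate the \wot-closed algebra $\fL_n$. If $T$ and $T^*$ both belong to $\fL_n$, then $T$ is scalar.

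We need the Frazho--Bunce--Popescu dilation in the following form; see \cite{Pop} and \cite[Section 3]{DKS}. If $A$ is a row coisometry on $\cH$, then there is a Cuntz family $S$ on a separable space $\cK\supseteq\cH$ with $S_i^*|_\cH=A_i^*$. The subspace $\cK\ominus\cH$ is invariant for $S$, and the restriction of $S$ to it is a multiple, possibly zero, of $(L_1,\dots,L_n)$. In particular,
\begin{equation}\label{vn}
 \|p(A)\|\le\|p\| \qquad\text{for every polynomial } p .
\end{equation}

The C*-algebra generated by $n$ isometries with orthogonal ranges, $2\le n\le\infty$, is nuclear \cite{Cuntz}. So its weak closure is injective \cite{CE}. A corner of an injective von Neumann algebra is injective. We also use the theorem of Connes \cite{Con} and Elliott \cite{Ell}; see \cite[Chapter XVI]{Tak}. It says that an injective von Neumann algebra with separable predual is the weak closure of an increasing union of unital finite dimensional $*$-subalgebras.

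Finally we recall part of the structure theorem \cite{DKP}. Let $\fS$ be a free semigroup algebra, and let $\fM$ be the von Neumann algebra that it generates. There is a largest projection $P\in\fS$ for which $P\fS P$ is self-adjoint, and it satisfies $\fS P=\fM P$. We call $P\fS P$ the \emph{von Neumann part} of $\fS$.

\section{Finite dimensional row coisometries}

In this section $\fF=M_{d_1}\oplus\dots\oplus M_{d_r}$ is a finite dimensional C*-algebra. A row coisometry $A$ in $\fF$ is \emph{generating} if every element of $\fF$ has the form $p(A)$. The first lemma rests on the cycle representations of \cite[Section 4]{DK}.

\begin{lem}\label{cycles}
Suppose that $n\ge2$ or that $\fF$ is abelian. Then the generating row coisometries are norm dense in the set of all row coisometries in $\fF$.
\end{lem}

\Prf Let $h_1,\dots,h_d$ be an orthonormal basis of $\bC^d$, and let $\lambda\in\bT$. Put
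\[
 C_1=\lambda h_1h_d^*,\qquad C_2=\sum_{k<d}h_{k+1}h_k^*,\qquad C_i=0\quad\text{for } i>2 .
\]
When $d=1$, only $C_1$ is needed. This is a row coisometry. It follows the primitive cycle $12^{d-1}$ with phase $\lambda$. Since
\[
 C_2^aC_1C_2^b=\lambda h_{a+1}h_{d-b}^* \qquad\text{for } 0\le a,b<d,
\]
it generates $M_d$. Also $\tr(C_1C_2^{d-1})=\lambda$.

Use such a tuple in each summand of $\fF$, with distinct phases. Two homomorphisms onto $M_d$ with the same kernel differ by an inner automorphism, and so have the same traces. Hence the $r$ evaluation maps have distinct maximal ideals as kernels. By the Chinese remainder theorem, the direct sum is generating. Call it $C$, and choose words $w_1,\dots,w_s$ so that $C_{w_1},\dots,C_{w_s}$ is a basis of $\fF$. For any tuple $B$ in $\fF$, let $D(B)$ be the determinant of $B_{w_1},\dots,B_{w_s}$ with respect to this basis. If $D(B)\ne0$, then $B$ is generating.

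Let $A$ be a row coisometry in $\fF$, regarded as a $1\times n$ matrix. The element $A^*C$ is a partial isometry in $M_n(\fF)$ from $C^*C$ to $A^*A$. It extends to a unitary $e^{iH}$ in $M_n(\fF)$, with $H=H^*$, and then $Ae^{iH}=C$. Each $Ae^{itH}$ is a row coisometry. The function $t\mapsto D(Ae^{itH})$ is real analytic and equals $1$ at $t=1$. So it is non-zero for arbitrarily small $t$.
\bx

Now let $A$ be a row coisometry that generates $M_d$. The map $\rho\mapsto\sum_iA_i^*\rho A_i$ is positive and preserves the trace, so it fixes a positive matrix $\rho$ of trace one. If $\rho v=0$, then $\sum_i\ip{\rho A_iv,A_iv}=0$. Thus $\ker\rho$ is invariant for $A$, and therefore $\rho$ is invertible.

Given a row coisometry $B$ on a Hilbert space $\cH$, we make $\B(\bC^d,\cH)$ into a Hilbert space by setting
\[
 \ip{Z,Z'}_\rho=\tr(\rho Z'^*Z),
\]
and we define
\[
 \Psi(Z)=\sum_i B_iZA_i^* .
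\]
The correspondence between fixed points and intertwiners in the next lemma is familiar from the theory of finitely correlated representations \cite{BJKW,DKS}.

\begin{lem}\label{fixed}
The map $\Psi$ is a contraction for $\|\cdot\|_\rho$. Moreover $\Psi(Z)=Z$ if and only if $B_i^*Z=ZA_i^*$ for all $i$.
\end{lem}

\Prf The invariance of $\rho$ and the relation $\sum_iB_iB_i^*=I$ give
\[
 \sum_i\|ZA_i^*\|_\rho^2=\|Z\|_\rho^2=\sum_i\|B_i^*Z\|_\rho^2 .
\]
Since $\ip{\Psi(Z),Z'}_\rho=\sum_i\ip{ZA_i^*,B_i^*Z'}_\rho$, the Cauchy--Schwarz inequality shows that $\Psi$ is contractive. The same identities give
\[
 \sum_i\|B_i^*Z-ZA_i^*\|_\rho^2=2\operatorname{Re}\ip{Z-\Psi(Z),Z}_\rho .
\]
So fixed points are intertwiners. Conversely, an intertwiner satisfies $\Psi(Z)=\sum_iB_iB_i^*Z=Z$.
\bx

We now average over words. It is essential that the polynomials below do not depend on $B$.

\begin{lem}\label{average}
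Let $A$ be a generating row coisometry in $\fF$. For each row coisometry $B$ on a Hilbert space $\cH$ there is a $*$-homomorphism $\theta_B:\fF\to\B(\cH)$, possibly non-unital, with the following property. Given $X\in\fF$ and $m\ge1$, there are polynomials $p_N\in\cP_m$ such that $p_N(A)\to X$, and $p_N(B)\to\theta_B(X)$ strongly for every $B$.
\end{lem}

\Prf Write $A=A^1\oplus\dots\oplus A^r$. Let $\rho_j$ and $\Psi_j$ be the objects attached above to $A^j$ and $B$, and let $E_j$ be the space of fixed points of $\Psi_j$.

Take $Z\in E_j$ and $Z'\in E_l$, and put $T=Z'^*Z$. By Lemma~\ref{fixed},
\[
 \sum_i A^l_i\,T\,(A^j_i)^*=\sum_i Z'^*B_iB_i^*Z=T .
\]
Apply Lemma~\ref{fixed} again, with $A^l$ in the role of $B$. We obtain $p(A^l)^*T=Tp(A^j)^*$ for every polynomial $p$. As $A$ is generating, $T=0$ when $l\ne j$, and $T$ is scalar when $l=j$. In the second case the scalar is $\ip{Z,Z'}_{\rho_j}$.

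Choose an orthonormal basis $(Z_{j,\alpha})_\alpha$ of each $E_j$. By the previous paragraph, all the operators $Z_{j,\alpha}$ are isometries with pairwise orthogonal ranges. Hence
\[
 \theta_B(X_1\oplus\dots\oplus X_r)=\sum_{j,\alpha}Z_{j,\alpha}X_jZ_{j,\alpha}^*
\]
defines a $*$-homomorphism. When $B=A$ acts on $\bigoplus_j\bC^{d_j}$, the space $E_j$ is spanned by the inclusion of the $j$th summand. So $\theta_A(X)=X$.

Since $\rho_j$ is invertible, it suffices by linearity to treat $X=u(\rho_jv)^*$, where $u,v\in\bC^{d_j}$. Define
\[
 q_k=\sum_{|w|=k}\ip{(A^j_w)^*u,v}\,w
 \qquad\text{and}\qquad
 p_N=\frac1N\sum_{k=m}^{m+N-1}q_k .
\]
For $\xi\in\cH$ we have
\[
 q_k(B)\xi=\sum_{|w|=k}B_w\,(\xi v^*)\,(A^j_w)^*u=\Psi_j^k(\xi v^*)\,u .
\]
By the mean ergodic theorem, the averages of the powers of $\Psi_j$ converge strongly to the orthogonal projection onto $E_j$. Also
\[
 \ip{\xi v^*,Z_{j,\alpha}}_{\rho_j}=\ip{Z_{j,\alpha}^*\xi,\rho_jv}.
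\]
Therefore
\[
 \lim_{N\to\infty}p_N(B)\xi
 =\sum_\alpha\ip{Z_{j,\alpha}^*\xi,\rho_jv}\,Z_{j,\alpha}u
 =\theta_B(X)\xi .
\]
The case $B=A$ gives $p_N(A)\to X$.
\bx

The norms of these polynomials may be much larger than $\|X\|$. Duality removes the excess. Density theorems of this kind for free semigroup algebras are proved in \cite{DLP}; here a direct argument is available.

\begin{prop}\label{interp}
Let $A$ be a generating row coisometry in $\fF$, and let $m\ge1$. Then
\[
 \{p(A):p\in\cP_m,\ \|p\|\le1\}
\]
is norm dense in the unit ball of $\fF$.
\end{prop}

\Prf This set is convex and balanced, and lies in the unit ball by \eqref{vn}. Suppose that its closure omits a contraction $X$. Then there is a linear functional $f$ on $\fF$ such that
\[
 |f(X)|>1 \qquad\text{and}\qquad |f(p(A))|\le\|p\|\quad\text{for all } p\in\cP_m .
\]
Extend $p\mapsto f(p(A))$ to a functional of norm at most one on $\cO_n$. Every such functional is a matrix coefficient of a representation. So there are a Cuntz family $S$ and vectors $\xi,\eta$ of norm at most one with
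\[
 f(p(A))=\ip{p(S)\xi,\eta}\qquad\text{for all } p\in\cP_m .
\]
Substitute the polynomials $p_N$ of Lemma~\ref{average} and let $N\to\infty$. This yields $f(X)=\ip{\theta_S(X)\xi,\eta}$. As $\theta_S$ is a $*$-homomorphism, $|f(X)|\le1$. This is a contradiction.
\bx

\section{Generic row coisometries}

Let $\fN$ be a von Neumann algebra on $\cH$, and let $\cX_n(\fN)$ be the set of row coisometries of length $n$ with entries in $\fN$. We give it the topology of strong convergence of the \emph{adjoints}. Thus $A\mapsto A^*$ identifies $\cX_n(\fN)$ with a strongly closed set of isometries from $\cH$ into $\cH^n$. If $(\zeta_j)$ is dense in the unit ball of $\cH$, then $\sum_j2^{-j}\|(A^*-B^*)\zeta_j\|$ is a complete metric for this topology. For each polynomial $p$, the map $A\mapsto p(A)^*$ is strongly continuous. A set is \emph{residual} if it contains a dense $G_\delta$.

\begin{defn}
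A row coisometry $A\in\cX_n(\fN)$ \emph{saturates} $\fN$ if, for each contraction $X\in\fN$, there are $p_m\in\cP_m$ with $\|p_m\|\le1$ such that $p_m(A)\to X$ in the weak operator topology.
\end{defn}

By \eqref{vn}, these sequences are bounded. So a saturating tuple generates $\fN$ as a weak-$*$ closed algebra, and a fortiori as a \wot-closed algebra.

\begin{prop}\label{generic}
Let $\fN$ be injective, and suppose that $n\ge2$ or that $\fN$ is abelian. Then the row coisometries which saturate $\fN$ form a residual subset of $\cX_n(\fN)$.
\end{prop}

\Prf Let $\fF_1\subseteq\fF_2\subseteq\cdots$ be unital finite dimensional $*$-subalgebras whose union is weakly dense in $\fN$.

We claim first that $\bigcup_k\cX_n(\fF_k)$ is dense in $\cX_n(\fN)$. Let $A\in\cX_n(\fN)$ and put $V=A^*$. By Kaplansky's density theorem, there are contractive columns $V_l$, each with entries in some $\fF_{k_l}$, that converge $*$-strongly to $V$. Then
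\[
 0\le I-|V_l|\le I-V_l^*V_l\to0 \quad\text{strongly}.
\]
In a summand $M_d$ of $\fF_{k_l}$, the column $V_l$ is an $nd\times d$ matrix. So we may write $V_l=W_l|V_l|$, where $W_l$ is an isometric column with entries in $\fF_{k_l}$. Now $W_l-V_l=W_l(I-|V_l|)$ tends strongly to zero. Hence $W_l^*\to A$ in $\cX_n(\fN)$, as claimed.

Let $\mathcal D$ be a countable norm dense subset of the unit ball of $\bigcup_k\fF_k$. For $X\in\mathcal D$ and $m\ge1$, let $\mathcal U(X,m)$ consist of those $A\in\cX_n(\fN)$ for which some $p\in\cP_m$ with $\|p\|\le1$ satisfies
\[
 \|(p(A)-X)^*\zeta_j\|<1/m \qquad\text{for } 1\le j\le m .
\]
This is a union of open sets, one for each $p$, and so it is open.

It is also dense. Indeed, a non-empty open set meets $\cX_n(\fF_k)$ for some $k$, and we may enlarge $k$ so that $X\in\fF_k$. By Lemma~\ref{cycles}, the open set contains a row coisometry $A$ that generates $\fF_k$. Proposition~\ref{interp} shows that $A\in\mathcal U(X,m)$.

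By Baire's theorem, the intersection of the sets $\mathcal U(X,m)$ is a dense $G_\delta$. Let $A$ belong to it. Then each $X\in\mathcal D$ is a \wot-limit of the required kind. The unit ball of $\fN$ is \wot-metrizable, and $\mathcal D$ is \wot-dense in it by Kaplansky's theorem. A diagonal argument shows that $A$ saturates $\fN$.
\bx

The next lemma is an analogue of the fact that a weakly generic contraction on Hilbert space is unitary \cite{Eis}.

\begin{lem}\label{cuntz}
If $\fM$ is properly infinite, then the Cuntz families form a dense $G_\delta$ in $\cX_n(\fM)$.
\end{lem}

\Prf A row coisometry $A$ is a Cuntz family exactly when $\|A\zeta\|=\|\zeta\|$ for all $\zeta$ in a countable dense subset of $\cH^n$. We always have $\|A\zeta\|\le\|\zeta\|$, and the function
\[
 A\mapsto\|A\zeta\|=\sup_{\|\eta\|\le1}|\ip{\zeta,A^*\eta}|
\]
is lower semicontinuous. So the Cuntz families form a $G_\delta$.

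Identify $\fM$ with the upper left corner of $M_n(\fM)$, and let $E$ be the unit of this corner. Since $\fM$ is properly infinite, $E$ is equivalent to the unit $I_n$ of $M_n(\fM)$. Moreover there are projections $E_k$ increasing to $E$ with $E-E_k\sim E$.

Let $A\in\cX_n(\fM)$, and regard $V=A^*$ as an element of $M_n(\fM)$ with $V^*V=E$. Then
\[
 I_n-VE_kV^*\ \ge\ V(E-E_k)V^*\ \sim\ E-E_k\ \sim\ I_n .
\]
By the Schr\"oder--Bernstein theorem for projections, there is a partial isometry $Y_k$ from $E-E_k$ to $I_n-VE_kV^*$. The column $V_k=VE_k+Y_k$ satisfies $V_k^*V_k=E$ and $V_kV_k^*=I_n$. So $V_k^*$ is a Cuntz family. Finally, $V_k-V=(V_k-V)(E-E_k)$ tends strongly to zero.
\bx

We can now characterize the self-adjoint free semigroup algebras.

\begin{thm}\label{main}
Let $\fM$ be a von Neumann algebra, and let $2\le n\le\infty$. The following are equivalent:
\begin{enumerate}
\item $\fM$ is a free semigroup algebra on $n$ generators.
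\item $\fM$ is generated as a weak-$*$ closed algebra by $n$ isometries with orthogonal ranges.
\item $\fM$ is injective and properly infinite.
\end{enumerate}
If these hold and $n$ is finite, then the Cuntz families which saturate $\fM$ are residual among all Cuntz families in $\fM$.
\end{thm}

\Prf Clearly (2) implies (1). If (1) holds, then $\fM$ contains two isometries with orthogonal ranges, so it is properly infinite. It is also the weak closure of the nuclear C*-algebra generated by the $n$ isometries. Hence it is injective.

Assume (3), and let $n$ be finite. By Proposition~\ref{generic} and Lemma~\ref{cuntz}, the saturating Cuntz families are residual in $\cX_n(\fM)$. This proves (2) and the last assertion.

For $n=\infty$, take a saturating Cuntz family $(S_1,S_2)$ and put $T_k=S_2^kS_1$ for $k\ge0$. These are isometries in $\fM$ with orthogonal ranges. Every word in $S_1,S_2$ whose last letter is $S_1$ is a product of the $T_k$. So the weak-$*$ closed algebra generated by the $T_k$ contains $XS_1$ for all $X\in\fM$. Taking $X=YS_1^*$ shows that it contains every $Y\in\fM$.
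\bx

\begin{cor}
The algebra $\B(\ell^2)$, the hyperfinite {\rm II}$_\infty$ factor, and every injective factor of type {\rm III}$_\lambda$, $0\le\lambda\le1$, are free semigroup algebras on two generators.
\end{cor}

A finite von Neumann algebra cannot be a free semigroup algebra. Nevertheless, if it is injective, it can be the von Neumann part of one.

\begin{thm}\label{part}
Let $\fN$ be a von Neumann algebra, and let $2\le n<\infty$. The following are equivalent:
\begin{enumerate}
\item $\fN$ is injective.
\item Some row coisometry in $\cX_n(\fN)$ saturates $\fN$.
\item $\fN$ is $*$-isomorphic to the von Neumann part of a free semigroup algebra on $n$ generators.
\end{enumerate}
\end{thm}

\Prf Proposition~\ref{generic} shows that (1) implies (2). The von Neumann part $P\fS P=P\fM P$ is a corner of an injective algebra, so (3) implies (1).

Suppose that $A$ saturates $\fN\subseteq\B(\cH)$. Let $S$ be its dilation on $\cK$, let $\fS$ be the free semigroup algebra generated by $S$, and let $P$ be the projection onto $\cH$. For every polynomial $p$ we have $Pp(S)=p(A)P$. Hence $P\fS P\subseteq\fN$.

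Given a contraction $X\in\fN$, choose $p_m$ as in the definition of saturation. Let $Y\in\fS$ be a \wot-cluster point of the contractions $p_m(S)$. Then $PY=XP$, and so $P\fS P=\fN$.

Now take $X=I$. On $P^\perp\cK$ the family $S$ is a multiple of the creation operators, and $p_m$ involves only words of length at least $m$. So $p_m(S)P^\perp\to0$ weakly, and $YP^\perp=0$. Thus $Y=P+P^\perp YP$. Since $\|Y\|\le1$, this forces $Y=P$. Hence $P\in\fS$.

It remains to show that $P$ is the largest projection in $\fS$ with a self-adjoint corner. We may suppose that $P\ne I$. Restriction to the invariant subspace $P^\perp\cK$ is a homomorphism $\pi$ of $\fS$ into an ampliation of $\fL_n$. Let $Q\in\fS$ be a projection such that $Q\fS Q$ is self-adjoint. For $T\in Q\fS Q$ we have $\pi(T^*)=\pi(T)^*$, so $\pi(T)$ is scalar. In particular $\pi(Q)$ is $0$ or $I$. If $\pi(Q)=I$, then $\pi(QS_1Q)=\pi(S_1)$ is not scalar. Therefore $\pi(Q)=0$, that is, $Q\le P$.
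\bx

\begin{eg}
The norm condition in the definition of saturation cannot be dropped. Let $u$ and $v$ be the canonical unitaries of orders $2$ and $3$ in the group von Neumann algebra of $\mathbb Z_2*\mathbb Z_3$. The row coisometry $(u/\sqrt2,v/\sqrt2)$ generates this factor as a \wot-closed algebra, because $u^*=u$ and $v^*=v^2$. But the factor is not injective, so no row coisometry saturates it.
\end{eg}

\section{Self-adjoint free semigroupoid algebras}

Let $G$ be a countable directed graph with source and range maps $s$ and $r$. Paths are written from right to left. A \emph{$G$-family} consists of non-zero orthogonal projections $P_x$, indexed by the vertices and summing to $I$, and partial isometries $S_e$, indexed by the edges, such that
\[
 S_e^*S_e=P_{s(e)} \qquad\text{and}\qquad \sum_{r(e)=x}S_eS_e^*\le P_x .
\]
The \wot-closed algebra that it generates is a \emph{free semigroupoid algebra of $G$} \cite{DDL}. For a path $p$, let $S_p$ be the product of the operators along $p$.

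The graph is \emph{transitive} if any vertex can be reached from any other. Following \cite{DK}, a transitive graph is \emph{strongly transitive} unless it is a single cycle or a single vertex with no edges.

Suppose that $G$ is transitive and has an edge, and fix a vertex $x$. Let $\Lambda$ be the set of cycles of positive length at $x$ which meet $x$ only at their two ends. Every cycle at $x$ is a product of elements of $\Lambda$, and every edge lies on an element of $\Lambda$. If $\Lambda$ has just one element, that cycle cannot repeat a vertex, since the repeated portion could be removed. Hence $|\Lambda|\ge2$ when $G$ is strongly transitive, while $|\Lambda|=1$ when $G$ is a cycle.

In any $G$-family, the operators $S_c$ for $c\in\Lambda$ are isometries on the range of $P_x$ with orthogonal ranges. They generate the corner $P_x\fS P_x$ of the free semigroupoid algebra $\fS$. The next lemma goes in the other direction. Let $\Pi$ be the set of paths which start at $x$ and never return to it, including the trivial path $x$.

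\begin{lem}\label{induce}
Let $(T_c)_{c\in\Lambda}$ be isometries with orthogonal ranges which generate a von Neumann algebra $\fM$ as a unital weak-$*$ closed algebra. Then there is a $G$-family which generates $\B(\ell^2(\Pi))\vtens\fM$ as a weak-$*$ closed algebra.
\end{lem}

\Prf Let $E_{p,q}$ be the matrix units of $\B(\ell^2(\Pi))$. With all sums taken over $p\in\Pi$, put $P_y=\sum_{r(p)=y}E_{p,p}\otimes I$ and
\[
 S_e=\begin{cases}
 \displaystyle\sum_{r(p)=s(e)}E_{ep,p}\otimes I &\text{if } r(e)\ne x,\\[3ex]
 \displaystyle\sum_{r(p)=s(e)}E_{x,p}\otimes T_{ep} &\text{if } r(e)=x .
 \end{cases}
\]
Each $P_y$ is non-zero by transitivity. The $T_c$ are isometries with orthogonal ranges, so these sums converge strongly and define a $G$-family in $\B(\ell^2(\Pi))\vtens\fM$. Let $\fS$ be the weak-$*$ closed algebra that it generates.

We have $P_x=E_{x,x}\otimes I$, and $S_c=E_{x,x}\otimes T_c$ for $c\in\Lambda$. So $\fS$ contains $E_{x,x}\otimes\fM$. For a non-trivial $p\in\Pi$, it also contains $S_p=E_{p,x}\otimes I$. Let $q$ be a shortest path from $r(p)$ to $x$. Then
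\[
 S_q=\sum_{r(p')=r(p)}E_{x,p'}\otimes T_{qp'},
 \qquad\text{whence}\qquad
 (E_{x,x}\otimes T_{qp}^*)\,S_q=E_{x,p}\otimes I .
\]
Thus $\fS$ contains $E_{p,p'}\otimes X$ for all $p,p'\in\Pi$ and $X\in\fM$. These span a weak-$*$ dense subspace.
\bx

\begin{thm}\label{graph}
Let $G$ be a countable strongly transitive graph. A von Neumann algebra $\fM$ is a free semigroupoid algebra of $G$ if and only if it is injective and properly infinite.
\end{thm}

\Prf Suppose that a $G$-family generates $\fM$. Then $P_x\fM P_x$ is a self-adjoint free semigroup algebra on $|\Lambda|\ge2$ generators. By Theorem~\ref{main}, it is injective and properly infinite. A path from $y$ to $x$ shows that $P_y$ is subequivalent to $P_x$, so $P_x$ has central cover $I$. In a countably decomposable algebra, a properly infinite projection with central cover $I$ is equivalent to $I$. Therefore $\fM\cong P_x\fM P_x$.

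Conversely, let $\fM$ be injective and properly infinite. Theorem~\ref{main} supplies the isometries required in Lemma~\ref{induce}. Since $\fM$ is properly infinite and $\Pi$ is countable, $\B(\ell^2(\Pi))\vtens\fM$ is $*$-isomorphic to $\fM$. A $*$-isomorphism of von Neumann algebras is a weak-$*$ homeomorphism. So it carries the $G$-family of the lemma to one that generates $\fM$.
\bx

The remaining graphs contribute only finite algebras of type I. This completes the classification.

\begin{prop}\label{rest}
A countable graph $G$ has a self-adjoint free semigroupoid algebra if and only if each connected component of $G$ is transitive. In that case these algebras are, up to $*$-isomorphism, exactly the direct sums with one summand for each component, where the summand is
\begin{enumerate}
\item $\bC$, for a single vertex with no edges;
\item $M_k\otimes\mathfrak Z$, with $\mathfrak Z$ any abelian von Neumann algebra, for a cycle of length $k$;
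\item any injective properly infinite von Neumann algebra, for a strongly transitive component.
\end{enumerate}
\end{prop}

\Prf Let $\fS$ be a self-adjoint free semigroupoid algebra of $G$. For each edge $e$, the operator $S_e^*$ is a non-zero element of $P_{s(e)}\fS P_{r(e)}$. So there is a path from $r(e)$ to $s(e)$, and each component is transitive. The sum of the $P_x$ over a component is a central projection in $\fS$. Thus $\fS$ is the direct sum of the algebras of the components. Conversely, a direct sum of families for the components generates the direct sum of their algebras. So we may assume that $G$ is transitive.

Case (1) is immediate, and case (3) is Theorem~\ref{graph}. Let $G$ be a cycle of length $k$. Each corner $P_y\fS P_y$ is generated by one isometry, so it is abelian. As the corner is self-adjoint, that isometry is unitary. Hence $S_eS_e^*=P_{r(e)}$ for every edge $e$. The $k$ vertex projections are therefore equivalent in $\fS$, and $\fS\cong M_k\otimes P_x\fS P_x$.

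Conversely, let $\mathfrak Z$ be abelian. Proposition~\ref{generic} with $n=1$ gives a unitary which generates $\mathfrak Z$ as a weak-$*$ closed algebra. Lemma~\ref{induce}, with $|\Lambda|=1$ and $|\Pi|=k$, then realizes $M_k\otimes\mathfrak Z$.
\bx

\end{document}
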